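# How Severe Is the Sign Problem of the Hubbard Model?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Determinant quantum Monte Carlo writes the partition function of the Hubbard model as the mean of a signed random weight. Since the work of Loh et al. (1990), the average sign has been expected to decay exponentially whenever no symmetry protects it. This expectation has rested on heuristic arguments and simulations. We prove it for the standard spin decoupling, with discrete or Gaussian fields, in every dimension $d\ge2$ and at every repulsion $U>0$. Suppose that the lattice is neither empty nor full, and that either the model is doped or its hopping is not bipartite. Then at low temperature the average sign lies between $e^{-C\beta N}$ and $e^{-c\beta N}$, uniformly for large systems of $N$ sites and for all small time steps. The proof requires no knowledge of the phase of the ground state.

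## 1 Introduction

### 1.1 Background

The determinant method of Blankenbecler et al. (1981) and Hirsch (1983) is a principal unbiased algorithm for interacting electrons. It replaces the interaction by independent random fields and integrates out the fermions, leaving a real weight $w$. Configurations are sampled in proportion to $|w|$, and observables are then divided by the *average sign*
$$\langle\mathrm{sign}\rangle=\mathbb E w\,/\,\mathbb E|w|.$$
For the half-filled model on a bipartite lattice, particle–hole symmetry gives $w\ge0$ (Hirsch, 1985). Other protecting symmetries are reviewed by Li and Yao (2019).

Loh et al. (1990) gave theoretical arguments and numerical data indicating that, without such a symmetry, the average sign decreases exponentially in the inverse temperature $\beta$. The law $\langle\mathrm{sign}\rangle\approx e^{-c\beta N}$ has since become the accepted reason why the doped Hubbard model is beyond the reach of the method. Iglovikov et al. (2015) tested it on many lattices, and observed that the scaling regime is itself hard to reach numerically. Fahy and Hamann (1991) gave a diffusion picture of the decay, and Iazzi et al. (2016) interpreted negative weights as geometric phases.

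The usual derivation identifies $c$ with a difference of two free energies. It shows only that $c\ge0$, and strict positivity is not automatic. There are models with negative weights whose average sign decays only algebraically (Zhang et al., 2022), and models in which it is found to tend to one (Li et al., 2022). The hardness theorem of Troyer and Wiese (2005) concerns worst-case Hamiltonians. Obstructions of the kind found by Hastings (2016) and Golan et al. (2020) concern the existence of a nonnegative representation and give no decay rate; Hangleiter et al. (2020) discuss this distinction. We know of no earlier proof of the exponential law for the doped Hubbard model in dimension two or more, at any interaction strength.

### 1.2 Our Contribution

The main result and its two ingredients are as follows.

- Theorem 1 proves the exponential law. It covers the doped square and cubic lattices. It also covers the $t$–$t'$ model and the triangular lattice, half filling included. The rate stays positive in the continuous-time limit.
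- Theorem 6 constructs a local operator that can be produced by nonnegative reweighting of the fields, but whose spatial average is negative in every state of low energy density.
- Theorem 11 shows that any such operator forces exponential decay in the space–time volume. This criterion uses no spectral gap, clustering or uniqueness of the ground state.

### 1.3 Overview

For every function $F$ of the fields with $0\le F\le1$,
$$\mathbb E|w|\ge\mathbb E[Fw].\tag{Test}$$
We construct $F$ so that the right-hand side exceeds $\mathbb Ew$ by an exponential factor. It slightly penalizes, in every space–time box, a family of rare field histories whose net weight is negative.

Section 2 defines the model and states the main theorem. Section 3 finds the rare histories. They permute the contents of the sites as in the 15-puzzle, which Bobrow et al. (2018) related to the Hubbard model in their study of Nagaoka ferromagnetism. Section 4 shows that the gains from different boxes multiply, and Section 5 discusses the excluded parameters. Two locality estimates are proved in the Appendix.

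### 1.4 Notation

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ and $N=L^d$. The fermion operators $c_{x\uparrow},c_{x\downarrow}$ act on a Fock space of dimension $4^N$. We write
$$n_{xs}=c_{xs}^*c_{xs},\qquad m_x=n_{x\uparrow}-n_{x\downarrow},\qquad q_x=n_{x\uparrow}+n_{x\downarrow}-1.$$
Thus $m_x$ has spectrum $\{0,\pm1\}$, and $m_x^2$ projects onto single occupancy of $x$. An operator is *even and supported in $B$* if it is an even polynomial in the fermion operators of $B$. Even operators with disjoint supports commute. Norms are operator norms. Constants $C$ may change between lines, but never depend on $L$, $\beta$ or the time step $\varepsilon$.

## 2 The Average Sign

### 2.1 Hamiltonian

Let $t:\mathbb Z^d\to\mathbb R$ be even and finitely supported, with $t(0)=0$ and $t(x)=1$ when $|x|=1$. The Hamiltonian is $H=K+V$, where
$$K=-\sum_{x,y,s}t(x-y)c_{xs}^*c_{ys}-\mu\sum_xq_x,\qquad V=-\frac U2\sum_xm_x^2 .$$
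Up to a constant, $V$ equals $U\sum_x(n_{x\uparrow}-\frac12)(n_{x\downarrow}-\frac12)$.

Let $E_0$ be the lowest eigenvalue of $H$. For a cube $B$ of side $\ell$, let $H_B$ be the sum of the terms of $H$ supported in $B$. Deleting a hopping term changes the lowest eigenvalue by a bounded amount. The usual tiling argument therefore gives a number $e(\mu)$ with
$$E_0=e(\mu)N+O(L^{d-1}),\qquad \min\operatorname{spec}H_B=e(\mu)|B|+O(\ell^{d-1}).\tag{1}$$
The function $e$ is concave, and the ground-state density is $1-e'(\mu)$. The empty and full states give $e(\mu)\le-|\mu|$, with equality for large $|\mu|$.

**Assumptions 1.** We have $d\ge2$, $U>0$, and:

(i) $e(\mu)<-|\mu|$;

(ii) at least one of the following holds:

- (D) $e(\mu)<e(\mu')$ for some $\mu'$;
- (F) $t(v)\ne0$ for some $v$ with even coordinate sum.

By concavity, (i) says that the density is strictly between $0$ and $2$. Condition (D) says that the model is doped, meaning that the density is below $1$ or above $1$. At a kink of $e$, these statements refer to both one-sided densities together. Condition (F) says that the hopping is frustrated, meaning that its graph is not bipartite. The triangular lattice is the case $d=2$, $t(\pm(1,1))=1$.

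### 2.2 Auxiliary Fields

Let $n_\beta=\beta/\varepsilon$ be an integer. Let $\xi_{x,k}$, for $x\in\Lambda$ and $1\le k\le n_\beta$, be independent copies of a variable $\xi$ that is either uniform on $\{\pm1\}$ or standard Gaussian. Define $\lambda>0$ by $\mathbb Ee^{\lambda\xi}=e^{\varepsilon U/2}$, and set
$$A_k=e^{-\varepsilon K/2}\exp\Big(\lambda\sum_x\xi_{x,k}m_x\Big)e^{-\varepsilon K/2},\qquad w=\operatorname{Tr}(A_1\cdots A_{n_\beta}).$$
Taking the trace over each spin species gives the familiar form
$$w=e^{-\beta\mu N}\prod_{\pm}\det\Big(I+\prod_ke^{\varepsilon(t+\mu)}e^{\pm\lambda\operatorname{diag}(\xi_{\cdot,k})}\Big),$$
where $t$ now denotes the hopping matrix. Products over $k$ are always ordered from left to right.

Put $S=e^{-\varepsilon K/2}e^{-\varepsilon V/2}$ and $\phi(\xi,m)=e^{\lambda\xi m-\varepsilon Um^2/2}$. For $m\in\{0,\pm1\}$ we have $\mathbb E\phi(\xi,m)=1$. Hence
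$$A_k=S\prod_x\phi(\xi_{x,k},m_x)\,S^*,\qquad T:=\mathbb EA_k=SS^*,\qquad\mathbb Ew=\operatorname{Tr}T^{n_\beta}>0.$$
Since $\lambda^2=\varepsilon U+O(\varepsilon^2)$ and $\xi$ is symmetric, for fixed $z\in\mathbb C$ we also have
$$\mathbb E\big[e^{z\lambda\xi}\phi(\xi,m)\big]=\exp\big(\tfrac12\varepsilon Uz^2+\varepsilon Uzm+O(\varepsilon^2)\big).\tag{Tilt}$$
Thus tilting the law of a field inserts a magnetic field.

**Theorem 1.** *Let Assumptions 1 hold. There are positive constants $c,C,\beta_0,L_0,\varepsilon_0$, depending only on $d,t,U,\mu$, such that*
$$e^{-C\beta N}\le\langle\mathrm{sign}\rangle\le e^{-c\beta N}$$
*for all $\beta\ge\beta_0$, $L\ge L_0$ and $\varepsilon\le\varepsilon_0$.*

The proof is completed in Section 4. The following consequences are immediate.

**Corollary 2.** *In the setting of Theorem 1, replacing $w$ by $|w|$ lowers the free energy per site by at least $c$. The mean sign of $k$ independent samples from the law weighted by $|w|$ has relative variance at least $(e^{2c\beta N}-1)/k$.*

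### 2.3 Short Imaginary Times

By a *support* we mean a single site or a pair $\{x,y\}$ with $t(x-y)\ne0$. Each site lies in the same number $\Delta$ of supports. A *generator* is a sum $G=\sum_XG_X$ over supports, where $G_X$ is even, supported in $X$, and of norm at most $b_0$. It need not be self-adjoint. We fix $b_0$ so that $K$, $V$ and $H$ are generators, and put
$$\tau=(64b_0\Delta)^{-1},\qquad n=\lfloor\tau/\varepsilon\rfloor.$$
An *admissible product* is a finite product of even one-site unitaries and of factors $e^{s_iG_i}$. Here the $G_i$ are generators, the $s_i$ are real, and the *length* $s=\sum|s_i|$ is at most $4\tau$.

We need the commutator expansion of Robinson (1968) in the following form.

**Proposition 3.** *Let $O$ be even and supported on $k$ sites, and let $W$ be an admissible product of length $s$. Then*
$$WOW^{-1}=\sum_{p\ge0}\sum_{\mathbf X\in\mathcal X_p}O_{\mathbf X},\qquad \|O_{\mathbf X}\|\le\frac{2^k}{|\mathcal X_p|}\Big(\frac{s}{16\tau}\Big)^p\|O\|.$$
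*The finite index sets $\mathcal X_p$ depend only on the support of $O$. The term $O_{\mathbf X}$ involves only those local terms and unitaries of $W$ that lie in a set of at most $k+p$ sites determined by $\mathbf X$.*

*In particular, $\|WOW^{-1}\|\le2^{k+1}\|O\|$. If $W$ contains no one-site unitaries, then $\|WOW^{-1}-O\|\le C2^ks\|O\|$.*

Write $O(u)=e^{-uH}Oe^{uH}$. For a fixed local $O$, apply the proposition to $O$ and to $[H,O]$. It shows that $O(u)$ is bounded and Lipschitz on $|u|\le4\tau$, uniformly in $L$. The discrete analogue of $m_x(k\varepsilon)$ is
$$m_{x,k}=(T^{k-1}S)\,m_x\,(T^{k-1}S)^{-1},\qquad1\le k\le n.$$

**Proposition 4.** *(i) As $\varepsilon\to0$, $\|m_{x,k}-m_x(k\varepsilon)\|\to0$ uniformly in $L$, $x$ and $k\le n$.*

*(ii) For small $\varepsilon$, the operator $H_\varepsilon=-\varepsilon^{-1}\log T$ satisfies $\|H_\varepsilon-H\|\le C\varepsilon N$.*

## 3 The Role of Exchange

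Fix a cube $B$ whose side $\ell\ge3$ exceeds the range of $t$. Let $B_1,\dots,B_J$ be disjoint translates of $B$ in $\Lambda$, with $J=\lfloor L/\ell\rfloor^d$. A subscript $j$ denotes translation from $B$ to $B_j$.

**Definition 5.** A *word* of duration $u_p$ is an operator
$$\alpha\,e^{h_1\cdot m(u_1)}\cdots e^{h_p\cdot m(u_p)},\qquad \alpha>0,\quad h_i\in\mathbb R^B,\quad0\le u_1\le\dots\le u_p,$$
where $h\cdot m(u)=\sum_{x\in B}h_xm_x(u)$ and the parameters do not depend on $L$. An even operator supported in $B$ is *attainable* if, for every $\eta>0$, some word of duration at most $\eta$ lies within $\eta$ of it for all large $L$.

**Theorem 6.** *Let Assumptions 1 hold. For a suitable $\ell$, there is a self-adjoint operator $R$, equal to a finite sum of attainable operators, such that for all large $L$*
$$\sum_{j=1}^JR_j\le-3J+C(H-E_0).\tag{2}$$

We first establish four lemmas. The first two identify a finite group of attainable operations. The other two describe states of low energy.

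### 3.1 Attainable Operators

Inside $B$ put $a_x=c_{x\uparrow}$ and $b_x=(-1)^xc_{x\downarrow}^*$, where $(-1)^x$ is the parity of the coordinate sum. These are fermion operators, and
$$m_x=a_x^*a_x+b_x^*b_x-1,\qquad q_x=a_x^*a_x-b_x^*b_x.$$
Let $P_z$ project onto $m_z=-1$. On its range both new modes at $z$ are empty, and we call $z$ a *blank*.

The terms of $-H$ that raise $m_z$ and lower $m_y$ sum to
$$\Gamma_{zy}=t(z-y)\big(c_{z\uparrow}^*c_{y\uparrow}+c_{y\downarrow}^*c_{z\downarrow}\big)=t(z-y)\big(a_z^*a_y-(-1)^{z-y}b_z^*b_y\big).$$
For a permutation $\pi$ of $B$, let $\Pi_\pi$ be its second quantization in the modes $a,b$. This unitary sends $a_x$ to $a_{\pi x}$ and $b_x$ to $b_{\pi x}$, and it fixes states in which all sites of $B$ are blank.

The next lemma isolates one term of $H$ by a large conjugation, a device familiar from geometric control (Jurdjevic and Kupka, 1981).

**Lemma 7** (Elementary operations). *Products, positive multiples and limits of attainable operators are attainable. The operators $P_z$ and $e^{s\Gamma_{zy}}$ are attainable for distinct $z,y\in B$ and $s>0$.*

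*Proof.* Multiples and limits are immediate. For a product $Y_1Y_2$, first choose a word approximating $Y_2$. Then choose a word approximating $Y_1$, of duration $u$ so small that adding $u$ to all times in the word for $Y_2$ changes it as little as we wish. This is possible because $m_x(\cdot)$ is uniformly Lipschitz. Now concatenate the two words.

The projection $P_z$ is the limit of $e^{-h}e^{-hm_z}$ as $h\to\infty$.

Finally, let $D=(s/u)^{(m_z-m_y)/2}$. Conjugation by $D$ multiplies $\Gamma_{zy}$ by $s/u$. It multiplies every other hop involving $z$ or $y$ by a factor $O(u^{-1/2})$, and fixes the remaining terms of $H$. Hence $O_u=-u(DHD^{-1}-H)$ has a fixed finite support and tends to $s\Gamma_{zy}$ as $u\to0$. The operator
$$De^{-uH}D^{-1}e^{uH}=e^{-uH+O_u}e^{uH}$$
is a word of duration $u$. It equals $W(1)$, where $W'(r)=W(r)O_u(ru)$ and $W(0)=I$. By Proposition 3, $O_u(ru)\to s\Gamma_{zy}$ uniformly in $r\in[0,1]$ and in $L$. Thus $W(1)\to e^{s\Gamma_{zy}}$. ∎

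We use the following theorem of Wilson (1974). Take a finite simple graph that is 2-connected, bipartite and not a cycle. Place distinct tiles on all vertices but one. A move slides a neighbouring tile onto the empty vertex. Then the permutations of the tiles that can be achieved while returning the empty vertex to its place are exactly the even permutations.

The nearest-neighbour graph of $B$ satisfies these hypotheses because $d\ge2$. Puzzles with several blanks are treated in general by Kornhauser et al. (1984). We derive the case that we need.

**Lemma 8** (Two blanks). *Let $z\ne z'$ lie in $B$.*

*(i) The operator $\Pi_\pi P_zP_{z'}$ is attainable for every permutation $\pi$ of $B$.*

*(ii) Suppose that (F) holds. For one fixed choice between $\nu_x=a_x^*a_x$ and $\nu_x=b_x^*b_x$, the operator $(-1)^{\nu_x}P_zP_{z'}$ is attainable for every $x\in B\setminus\{z,z'\}$.*

*Proof.* Suppose that $t(z-y)\ne0$, and write $\Gamma_{zy}/|t(z-y)|=\varsigma_aa_z^*a_y+\varsigma_bb_z^*b_y$ with signs $\varsigma_a,\varsigma_b$. The exponential of this operator substitutes
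$$a_y^*\mapsto a_y^*+\varsigma_aa_z^*,\qquad b_y^*\mapsto b_y^*+\varsigma_bb_z^*.$$
If $z$ is initially blank and $y$ is finally blank, only the second terms survive. Therefore
$$P_y\,e^{\Gamma_{zy}/|t(z-y)|}\,P_z=\Pi_{(z\,y)}\,\varsigma_a^{\,a_y^*a_y}\varsigma_b^{\,b_y^*b_y}\,P_z,\tag{3}$$
and this operator is attainable.

For nearest neighbours both signs are positive, so (3) is a sliding move. Exchanging two blanks acts trivially. To prove (i), it therefore suffices to connect any two arrangements of $|B|-2$ tiles and two unlabelled blanks.

Moves are reversible. By 2-connectivity we can bring the blanks to two prescribed sites, moving the second along a path that avoids the first. Two arrangements with the blanks there differ by a permutation of the tiles. Regard one blank as an extra tile, and choose the prescribed sites at even distance. By Wilson's theorem, sliding the other blank reaches every even permutation of $B$ that leaves it on either of these sites. Since we are free to compose with the exchange of the two blanks, we obtain every permutation of the tiles.

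For (ii), choose $z_1,y_1\in B$ with $z_1-y_1=v$. Exactly one sign in (3) is negative for this pair, and we let $\nu$ count that species. Use (i) to move $z$ to $z_1$ and $x$ to $y_1$. Apply (3), and use (i) again to undo the resulting permutation. What remains is $(-1)^{\nu_x}P_zP_{z'}$. ∎

### 3.2 States of Low Energy

Put $Q_B=\sum_{x\in B}q_x$ and $M_B=\sum_{x\in B}m_x$. Fix one of the alternatives (D), (F) that holds, and define
$$Z=|Q_B|\ \text{ in case (D)},\qquad Z=|B|-|M_B|\ \text{ in case (F)}.$$
The operator $Z$ takes nonnegative integer values and commutes with $H_B$. A hop across the boundary of $B$ changes it by at most one.

We show that small values of $Z$ are super-exponentially rare. This phenomenon is known from the emptiness formation probability; see Crawford et al. (2016) for rigorous bounds in spin systems and Baweja et al. (2026) for a general hydrodynamic theory. Here a discrete estimate in the manner of Agmon (1982) suffices.

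**Lemma 9** (Rigidity). *There are $\kappa,C_1>0$, independent of $\ell$, with the following property. Let $\Theta$ be the projection onto $Z\le\kappa|B|/2$. For all large $\ell$ and all large $L$,*
$$\sum_j\Theta_j\le H-E_0+J\,(C_1/\ell)^{\kappa|B|}.$$

*Proof.* Constants in this proof are independent of $\ell$. We first find $\kappa,\gamma>0$ such that, for large $\ell$,
$$H_B\ge(e(\mu)+2\gamma)|B|\quad\text{on the subspace }Z\le\kappa|B|.\tag{4}$$
In case (D), this follows from (1) and the identity $H_B^\mu=H_B^{\mu'}+(\mu'-\mu)Q_B$.

In case (F), suppose by symmetry that $M_B\ge0$. Then $Z$ is the number of down electrons plus the number of missing up electrons. The hopping energy is thus at least $-\|t\|_1Z$, and $|Q_B|\le Z$. Hence $H_B\ge-U|B|/2-CZ$. On the other hand, cover the lattice by nearest-neighbour dimers, and place each in its two-electron ground state. Each dimer has energy $-U/2-\sqrt{U^2/4+4}<-U$, and hopping between dimers has mean zero. Thus $e(\mu)<-U/2$, which gives (4).

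Now let $\psi$ be a normalized ground state of $H'=H-\sum_i\Theta_i$, with energy $E'$. Fix $j$, and write
$$H'=H_{B_j}+H_{\rm out}+H_\partial .$$
Here $H_{\rm out}$ is supported outside $B_j$, and $H_\partial$ consists of $-\Theta_j$ and the hops across the boundary. We have $\|H_\partial\|\le C\ell^{d-1}$, so
$$E'\le e(\mu)|B|+\min\operatorname{spec}H_{\rm out}+C\ell^{d-1}.$$
Let $\chi_k$ project onto $Z_j\le k$. For integers $k\le\kappa|B|$ and large $\ell$, (4) now gives
$$\chi_k(H'-E')\chi_k\ge\gamma|B|\chi_k.$$
The eigenvalue equation gives
$$\chi_k(H'-E')\chi_k\psi=-\chi_kH_\partial(\chi_{k+1}-\chi_k)\psi .$$
Together these imply $\|\chi_k\psi\|\le(C_1/\ell)\|\chi_{k+1}\psi\|$.

Iterate this for $\lfloor\kappa|B|/2\rfloor\le k\le\lfloor\kappa|B|\rfloor$, which is at least $\kappa|B|/2$ steps. We obtain $\langle\psi,\Theta_j\psi\rangle\le(C_1/\ell)^{\kappa|B|}$. Hence $E'\ge E_0-J(C_1/\ell)^{\kappa|B|}$, and the inequality $H'\ge E'$ proves the lemma. ∎

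**Lemma 10** (Single occupancy). *There is $s_0>0$ such that, for all large $L$,*
$$\sum_{x\in\Lambda}m_x^2\ge s_0N-C(H-E_0).$$

*Proof.* A self-adjoint hopping term $h$ involving $x$ changes the parity of the number of electrons at $x$. Thus
$$h=m_x^2h(1-m_x^2)+(1-m_x^2)hm_x^2,$$
and so $h\ge-\|h\|(\delta+\delta^{-1}m_x^2)$ for every $\delta>0$. Summing over the terms of $H$ gives
$$H\ge-(|\mu|+C\delta)N-(C/\delta+U/2)\sum_xm_x^2 .$$
By Assumptions 1(i) and (1), there is $\gamma'>0$ with $E_0\le-(|\mu|+2\gamma')N$ for large $L$. Choose $\delta$ with $C\delta\le\gamma'$, and rearrange. ∎

### 3.3 A Negative Local Operator

*Proof of Theorem 6.* Fix an integer $r\ge4/\kappa$. For each unordered pair $\{z,z'\}\subset B$, divide $B\setminus\{z,z'\}$ into at most $|B|/r+1$ cells of at most $r$ sites each. Let $\mathcal G_{zz'}$ be the group generated by the $\Pi_\pi$ that permute sites within cells. In case (F), include among the generators the operators $(-1)^{\nu_x}$ for $x\in B\setminus\{z,z'\}$.

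This group has order at most $(2r)^{|B|}$ and commutes with $P_zP_{z'}$. By Lemma 8,
$$R_{zz'}=\sum_{\Pi\in\mathcal G_{zz'}\setminus\{I\}}\Pi\,P_zP_{z'}=\big(|\mathcal G_{zz'}|\,\mathcal I_{zz'}-I\big)P_zP_{z'}$$
is a sum of attainable operators. Here $\mathcal I_{zz'}$ is the orthogonal projection onto invariant vectors.

Suppose that an occupation basis vector has two sites in one cell with the same nonzero value of $q$. Their transposition exchanges two identical fermions and changes the sign of the vector. The vector is therefore orthogonal to all invariant vectors. On the range of $\mathcal I_{zz'}P_zP_{z'}$, each cell consequently has charge $0$ or $\pm1$. For large $\ell$ this gives
$$|Q_B|\le|B|/r+1\le\kappa|B|/2.$$
In case (F), the species counted by $\nu$ is also absent from $B$ on this range, so $Z=|Q_B|$ there. In both cases $\mathcal I_{zz'}P_zP_{z'}\le\Theta$, and hence
$$R_{zz'}\le(2r)^{|B|}\Theta-P_zP_{z'}.$$

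The global spin flip preserves $H$ and $Z$ and sends $m_x$ to $-m_x$. It therefore maps words to words and preserves attainability. Let $R$ be the sum of all the $R_{zz'}$ and of their images under the spin flip.

If $B$ has $k_\downarrow$ and $k_\uparrow$ singly occupied sites of the two spins, the subtracted projections add up to
$$\binom{k_\downarrow}2+\binom{k_\uparrow}2\ge k_\downarrow+k_\uparrow-2.$$
Thus
$$R\le|B|^2(2r)^{|B|}\Theta+2-\sum_{x\in B}m_x^2.\tag{5}$$
Choose $\ell$ so large that
$$|B|^2(2r)^{|B|}(C_1/\ell)^{\kappa|B|}\le1,\qquad s_0|B|\ge12.$$
For large $L$, the boxes leave at most $s_0N/2$ sites uncovered. Summing (5) over the boxes, and using Lemmas 9 and 10, gives
$$\sum_jR_j\le3J-\tfrac12s_0N+C(H-E_0).$$
Since $s_0N/2\ge s_0|B|J/2\ge6J$, we obtain (2). ∎

## 4 From One Box to the Whole Lattice

From now on $\ell$ and $R$ are fixed, and constants may depend on them. In particular $N\le CJ$. We always take $L$ large and $\varepsilon$ small.

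**Theorem 11.** *Let $U>0$. Suppose that a self-adjoint finite sum $R$ of attainable operators satisfies (2) for all large $L$. Then the upper bound in Theorem 1 holds.*

Three lemmas precede the proof. They realize $R$ by a bounded function of the fields, differentiate the effect of using this function in all boxes at once, and integrate the resulting inequality.

### 4.1 A Bounded Test Function

Given finitely many disjoint intervals $I_i\subset(0,\tau)$, define the vector of integrated fields
$$\zeta=(\zeta_{x,i})_{x\in B,\,i},\qquad\zeta_{x,i}=\lambda\sum_{k:\,k\varepsilon\in I_i}\xi_{x,k}.$$

**Lemma 12** (Realization). *There are intervals $I_i$ and a nonnegative trigonometric polynomial*
$$g(\zeta)=\sum_{\omega\in\Omega}g_\omega e^{\mathrm i\omega\cdot\zeta},$$
*all independent of $L$ and $\varepsilon$, such that $Y=\mathbb E[g(\zeta)A_1\cdots A_n]\,T^{-n}$ satisfies $\|Y-R\|\le1$.*

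*Proof.* Averaging the fields outside $B$ turns $A_1\cdots A_nT^{-n}$ into
$$\mathcal M=\prod_{k=1}^n\prod_{x\in B}\phi(\xi_{x,k},m_{x,k}).$$
A function of $m_{x,k}$ is a polynomial of degree at most two in it, and $\|m_{x,k}\|\le4$. The factors of $\mathcal M$ are independent, have mean $I$, and satisfy $\mathbb E\|\phi-I\|^2\le C\varepsilon$. Applying them to a unit vector $\psi$ one at a time gives
$$\mathbb E\|\mathcal M\psi\|^2\le(1+C\varepsilon)^{|B|n}\le C.$$
By the Cauchy–Schwarz inequality,
$$\|\mathbb E[f(\zeta)\mathcal M]\|\le C\big(\mathbb E|f(\zeta)|^2\big)^{1/2}.\tag{6}$$

Next consider a word of duration less than $\tau$. After an arbitrarily small change, its times are distinct and positive. For small $\delta$ take
$$I_i=(u_i,u_i+\delta],\qquad f=\exp\Big(\sum_{x,i}\frac{h_{i,x}\zeta_{x,i}}{U\delta}\Big).$$
By (Tilt), $\mathbb E[f\mathcal M]$ is a scalar times the ordered product of the factors
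$$\exp\big((\varepsilon/\delta)h_{i,x}m_{x,k}\big)+O_\delta(\varepsilon^2),\qquad k\varepsilon\in I_i,\quad x\in B.$$
The scalar has a positive limit as $\varepsilon\to0$. Proposition 4(i) gives $\|m_{x,k}-m_x(u_i)\|\le C\delta+o(1)$, and each interval contains $\delta/\varepsilon+O(1)$ steps. By telescoping, a fixed positive multiple of $\mathbb E[f\mathcal M]$ is within $C\delta+o(1)$ of the word.

Do this for words approximating the summands of $R$, and pass to a common refinement of the intervals. We obtain a finite positive combination $g_0$ of real exponentials with $\|\mathbb E[g_0(\zeta)\mathcal M]-R\|\le\frac12$.

The coordinates of $\zeta$ satisfy $\mathbb Ee^{z\zeta_{x,i}}\le e^{Cz^2}$ for real $z$, uniformly in $\varepsilon$. Multiply $g_0$ by a continuous compactly supported cutoff, with values in $[0,1]$ and equal to one on a large cube. Extend the result periodically with a still larger period. Then approximate it uniformly by a Fejér mean $g$, which is nonnegative. The Gaussian tail bound makes the $L^2$ error of these steps as small as we wish, uniformly in $\varepsilon$. Now apply (6). ∎

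### 4.2 Many Boxes

Let $\zeta_j$ be the integrated fields in $B_j$. For $\theta\ge0$ define
$$F_\theta=\prod_{j=1}^J\big(1-\theta g(\zeta_j)\big),\qquad X_\theta=\mathbb E[F_\theta A_1\cdots A_n].$$
Then $X_0=T^n$, and $0\le F_\theta\le1$ when $\theta\sup g\le1$.

The operators produced in different boxes do not commute, and $\theta J$ will be large. We handle this with an operator form of the Kirkwood–Salsburg argument (see Ruelle, 1969). Constants below are independent of $\theta$.

**Lemma 13** (Derivative). *There is $\theta_1>0$, independent of $L$ and $\varepsilon$, such that for $0<\theta\le\theta_1$ and every vector $\psi$,*
$$\Big\|\frac{dX_\theta}{d\theta}\psi+\sum_jY_jX_\theta\psi\Big\|\le C\theta J\|X_\theta\psi\|.\tag{7}$$
*Moreover,*
$$\|T^{-n}X_\theta\|\le e^{C\theta J}.\tag{8}$$

*Proof.* **Expansion.** Give each box a label $\sigma_j\in\Omega\cup\{\circ\}$, where $\circ$ selects the term $1$ in $1-\theta g$. Then
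$$X_\theta=\sum_\sigma\mathrm{wt}(\sigma)\,\mathcal U(\sigma),$$
where
$$\mathrm{wt}(\sigma)=\prod_{j:\,\sigma_j\ne\circ}(-\theta g_{\sigma_j}),\qquad\mathcal U(\sigma)=\prod_{k=1}^nSD_k(\sigma)S^*,\qquad D_k(\sigma)=\prod_xf_{x,k}(m_x).$$
We have $f_{x,k}=1$ unless $x$ lies in a box with label $\omega\in\Omega$ and $k\varepsilon$ lies in some $I_i$. In that case (Tilt) gives
$$f_{x,k}(m)=\exp\big(-\tfrac12\varepsilon U\omega_{x,i}^2+\mathrm i\varepsilon U\omega_{x,i}m+O(\varepsilon^2)\big)=1+O(\varepsilon).$$
Up to a scalar, $D_k(\sigma)$ is thus a product of one-site unitaries and of $e^{\varepsilon G}$, where the one-site terms of $G$ have norm $O(\varepsilon)\le b_0$. Every partial product of $\mathcal U(\sigma)$ is therefore a scalar multiple of an admissible product.

Moving all factors $f_{x,k}$ to the right gives
$$T^{-n}\mathcal U(\sigma)=\prod_{k,x}f_{x,k}(T^{-n}m_{x,k}T^n).$$
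By Proposition 3, each nontrivial factor has norm at most $1+C\varepsilon$. Each labelled box thus contributes at most a constant factor. Hence $\|T^{-n}X_\theta\|\le(1+C\theta)^J$, which proves (8).

**Adding one label.** For an operator-valued function $\Psi$ of $\sigma$, define
$$\|\Psi\|_\star=\inf\sum_{A\subset\{1,\dots,J\}}2^{|A|}\max_\sigma\|\Psi_A(\sigma)\|.$$
The infimum is over decompositions $\Psi=\sum_A\Psi_A$ in which $\Psi_A$ depends only on the labels in $A$. This norm is submultiplicative, and freezing labels does not increase it.

Suppose that $\sigma_j=\circ$. Changing this label to $\omega$ multiplies $\mathcal U(\sigma)$ on the left by
$$\mathcal Q_{j,\omega}(\sigma)=\prod_{k=1}^n\prod_{x\in B_j}f_{x,k}(W_km_xW_k^{-1}),\qquad W_k=\Big(\prod_{i<k}SD_i(\sigma)S^*\Big)S,$$
where $f_{x,k}$ corresponds to the label $\omega$. A set of $p+1$ sites meets at most $p+1$ boxes, so Proposition 3 gives
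$$\|W_km_xW_k^{-1}\|_\star\le\sum_{p\ge0}2^{p+1}\cdot2\cdot4^{-p}=8.$$
It follows that $\|\mathcal Q_{j,\omega}\|_\star\le(1+C\varepsilon)^{|B|n}\le C$.

**Partial labellings.** A partial labelling $\mathsf a$ assigns elements of $\Omega$ to $|\mathsf a|$ of the boxes. Write $\sigma\succ\mathsf a$ if $\sigma$ extends $\mathsf a$. By inclusion–exclusion, every function has a unique expansion
$$\Psi(\sigma)=\sum_{\mathsf a:\,\sigma\succ\mathsf a}\widehat\Psi(\mathsf a),\qquad\widehat\Psi(\varnothing)=\Psi(\circ,\dots,\circ).$$
We have $\|\widehat\Psi(\mathsf a)\|\le2^{|\mathsf a|}\max\|\Psi\|$, and the coefficient vanishes if $\mathsf a$ labels a box on which $\Psi$ does not depend. With $\varrho=1/(2|\Omega|)$, this yields
$$\sum_{\mathsf a}\varrho^{|\mathsf a|}\|\widehat\Psi(\mathsf a)\|\le\|\Psi\|_\star.\tag{9}$$

Define $\mathcal W(\mathsf a)=\sum_{\sigma\succ\mathsf a}\mathrm{wt}(\sigma)\mathcal U(\sigma)$. Then
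$$\mathcal W(\varnothing)=X_\theta,\qquad\sum_{|\mathsf a|=1}\mathcal W(\mathsf a)=\theta\frac{dX_\theta}{d\theta}.$$
Suppose that $\mathsf a$ assigns $\omega$ to box $j$, and let $\mathsf a'$ be the rest of $\mathsf a$. Let $\Psi(\sigma)=\mathbf 1_{\{\sigma_j=\circ\}}\mathcal Q_{j,\omega}(\sigma)$, with the labels of $\mathsf a'$ frozen. Then $\|\Psi\|_\star\le C$, and
$$\mathcal W(\mathsf a)=-\theta g_\omega\sum_{\sigma\succ\mathsf a'}\Psi(\sigma)\,\mathrm{wt}(\sigma)\,\mathcal U(\sigma)=-\theta g_\omega\sum_{\mathsf b}\widehat\Psi(\mathsf b)\,\mathcal W(\mathsf a'\cup\mathsf b).\tag{10}$$
The last sum is over partial labellings of boxes not labelled by $\mathsf a'$.

**Closing the estimate.** Fix $\psi$, and let
$$\mathcal N=\max_{\mathsf a}\varrho^{-|\mathsf a|}\|\mathcal W(\mathsf a)\psi\|.$$
By (9) and (10), each term of this maximum with $\mathsf a\ne\varnothing$ is at most $C\theta\mathcal N$. Choose $\theta_1$ with $C\theta_1<1$. The maximum is then attained at $\varnothing$, so
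$$\|\mathcal W(\mathsf a)\psi\|\le C\theta\varrho^{|\mathsf a|}\|X_\theta\psi\|\qquad(\mathsf a\ne\varnothing).$$
Insert this into (10) with $|\mathsf a|=1$, and separate the term $\mathsf b=\varnothing$:
$$\big\|\mathcal W(\mathsf a)\psi+\theta g_\omega\mathcal Q_{j,\omega}(\circ,\dots,\circ)X_\theta\psi\big\|\le C\theta^2\|X_\theta\psi\|.$$
Finally, $\sum_\omega g_\omega\mathcal Q_{j,\omega}(\circ,\dots,\circ)=Y_j$. Summing over $j$ and $\omega$ and dividing by $\theta$ proves (7). ∎

**Lemma 14** (Extensive gain). *There is $\theta_0>0$, independent of $L$ and $\varepsilon$, such that $0\le F_{\theta_0}\le1$ and $\|X_{\theta_0}\|\ge e^{\theta_0J}\|T\|^n$.*

*Proof.* The function $f(\theta)=\|X_\theta\|$ is locally Lipschitz. At a point of differentiability, choose unit vectors with $X_\theta\varphi=f(\theta)\psi$. Then $f'(\theta)=\operatorname{Re}\langle\psi,X_\theta'\varphi\rangle$. Lemma 12 and (7) give
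$$f'(\theta)\ge f(\theta)\Big(-\sum_j\langle\psi,R_j\psi\rangle-J-C\theta J\Big).\tag{11}$$
Using only the boundedness of $R$, we first obtain $f(\theta)\ge e^{-C\theta J}\|T\|^n$.

This forces $\psi$ to have low energy. Indeed, by Jensen's inequality and (8),
$$e^{n\varepsilon\langle\psi,H_\varepsilon\psi\rangle}\le\|T^{-n}\psi\|\le\frac{\|T^{-n}X_\theta\|}{f(\theta)}\le e^{C\theta J}e^{n\varepsilon\min\operatorname{spec}H_\varepsilon}.$$
Since $n\varepsilon\ge\tau/2$, Proposition 4(ii) gives
$$\langle\psi,(H-E_0)\psi\rangle\le C(\theta+\varepsilon)J.$$
Substituting (2) into (11), we find
$$f'(\theta)\ge\big(2-C(\theta+\varepsilon)\big)Jf(\theta)\ge Jf(\theta)$$
when $\theta$ and $\varepsilon$ are below fixed positive thresholds. Integrate up to a small $\theta_0$. ∎

### 4.3 Many Time Slabs

*Proof of Theorem 11.* Write $n_\beta=2nk+k'$ with $0\le k'<2n$, and put $X=X_{\theta_0}$. The $A_i$ are self-adjoint and identically distributed, and $F_{\theta_0}$ is real. Reversing the time order of the arguments of $F_{\theta_0}$ therefore replaces $X$ by $X^*$.

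Divide the first $2nk$ steps into slabs of $n$ steps. Let $F$ be the product over the slabs of $F_{\theta_0}$ and its reversal, used alternately. By (Test), independence and Lemma 14,
$$\mathbb E|w|\ge\operatorname{Tr}\big((XX^*)^kT^{k'}\big)\ge e^{-CN}\|X\|^{2k}\ge e^{-CN+2k\theta_0J}\|T\|^{2nk}.$$
Here we used $e^{-CN}\le T^{k'}\le e^{CN}$. On the other hand,
$$\mathbb Ew\le4^N\|T\|^{n_\beta}\le e^{CN}\|T\|^{2nk}.$$
Since $2k\ge\beta/\tau-2$ and $J\ge N/(2\ell)^d$, we conclude that
$$\langle\mathrm{sign}\rangle\le\exp\Big(CN-\frac{\theta_0}{\tau(2\ell)^d}\,\beta N\Big).$$
For large $\beta$, the term $CN$ is absorbed by halving the rate. ∎

*Proof of Theorem 1.* The upper bound follows from Theorems 6 and 11.

For the lower bound, work in the occupation basis. Form $K_+$ from $K$ by replacing each off-diagonal entry by minus its absolute value. Then $|e^{-\varepsilon K}|\le e^{-\varepsilon K_+}$ entrywise. The field factors are positive diagonal matrices, so
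$$\mathbb E|w|\le\operatorname{Tr}\big(e^{-\varepsilon K_+}e^{-\varepsilon V}\big)^{n_\beta}.\tag{12}$$
The symmetric matrix $K_+$ has absolute row sums at most $CN$. The right-hand side is therefore at most $4^Ne^{C\beta N}$. Also $\mathbb Ew\ge4^Ne^{-C\beta N}$, because $T\ge e^{-C\varepsilon N}$. ∎

## 5 Conclusions and Discussion

### 5.1 Comparison of Regimes

For nearest-neighbour hopping, the scope of Theorem 1 can be made explicit. The function $e$ is then even, so its maximizers form an interval $[-\mu_-,\mu_-]$, the half-filling plateau. Put $\mu_+=2d+U/2$.

**Proposition 15.** *Let $d\ge2$ and $U>0$, with nearest-neighbour hopping only. Then $\mu_-\le\sqrt{2d}+U/2<\mu_+$, and Assumptions 1 hold whenever $\mu_-<|\mu|<\mu_+$. If $|\mu|\ge\mu_+$, then $\langle\mathrm{sign}\rangle\ge4^{-N}$ for every $\beta$.*

*Proof.* Let $\epsilon(p)=-2\sum_i\cos p_i$, and integrate against normalized Lebesgue measure on $[-\pi,\pi]^d$. We have
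$$e(0)\ge-U/2-\int|\epsilon|\ge-U/2-\sqrt{2d}.$$
Together with $e(\mu)\le-|\mu|$, this bounds $\mu_-$.

Take $\mu\le0$; the other case follows by exchanging electrons and holes. A fully polarized Fermi sea gives
$$e(\mu)\le\mu+\int\min\{0,\epsilon-U/2-\mu\}.$$
This is strictly less than $-|\mu|$ when $|\mu|<\mu_+$.

Finally, let $\mu\le-\mu_+$. On the sector with $k$ electrons, the hopping part of $K_+$ has norm at most $2dk$, and $V\ge-Uk/2$. Thus $\|e^{-\varepsilon K_+}e^{-\varepsilon V}\|\le e^{-\varepsilon\mu N}$. By (12), $\mathbb E|w|\le4^Ne^{-\beta\mu N}$. The vacuum alone contributes $e^{-\beta\mu N}$ to $\mathbb Ew$. ∎

The threshold $\mu_+$ is therefore sharp. A similar relief of the sign problem in saturated magnets is described by D'Emidio et al. (2020). At $\mu=0$, with $L$ even, the average sign equals one. The only chemical potentials left undecided are $0<|\mu|\le\mu_-$, on the half-filling plateau.

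### 5.2 Summary and Future Work

We have proved the exponential sign problem for the doped or frustrated Hubbard model at every repulsive coupling. The mechanism is a comparison of two scales. Nonnegative weights would force the invariant subspace of a finite group to retain a probability that is only exponentially small in the volume of a box. A conservation law makes that probability super-exponentially small.

The result has three limitations. First, the constant $c$ comes from very rare field histories and is not an estimate of the rates seen in simulations. Second, the theorem concerns the grand-canonical algorithm at low temperature; it does not treat the projector algorithm or decay in the volume at high temperature. Third, it concerns the spin decoupling, so it does not rule out other efficient representations or algorithms.

A natural next question is whether every local decoupling of the doped model admits an operator like that of Theorem 6. It also remains to decide what happens on the bipartite half-filling plateau away from $\mu=0$.

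## Appendix

*Proof of Proposition 3.* Expand conjugation by each $e^{s_iG_i}$ as $\sum_ps_i^p\operatorname{ad}_{G_i}^p/p!$, and expand each generator into local terms. Conjugation by an even one-site unitary preserves norms and supports.

Collect terms according to the sequence $\mathbf X=(X_1,\dots,X_p)$ of supports in the nested commutators, listed from the innermost outwards. A term vanishes unless each $X_i$ meets the support of $O$ or an earlier member of the sequence. Let $\mathcal X_p$ be the set of sequences with this property. Each step adds at most one site, so
$$|\mathcal X_p|\le\Delta^pk(k+1)\cdots(k+p-1)\le\Delta^p\,p!\,2^{k+p}.$$
Each commutator costs a factor of at most $2b_0$. The multinomial theorem then gives $\|O_{\mathbf X}\|\le(2b_0s)^p\|O\|/p!$. Multiplying the two bounds and using $4b_0\Delta=1/(16\tau)$ proves the estimate. The last two assertions follow by summing a geometric series of ratio at most $1/4$. ∎

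*Proof of Proposition 4.* For (i), expand both operators in nested commutators of $m_x$ with $K$ and $V$. By Proposition 3, orders above $p_0$ contribute $O(4^{-p_0})$ uniformly. Each nested commutator of fixed order is bounded uniformly in $L$. It therefore suffices to compare the coefficients of a fixed sequence $(G_1,\dots,G_p)\in\{K,V\}^p$.

In $m_x(k\varepsilon)$ the coefficient is $(-k\varepsilon)^p/p!$. The factors of $T^{k-1}S$ divide $[0,(2k-1)\varepsilon]$ into intervals, marked alternately by $K$ and $V$. These have length $\varepsilon$, except for the two end intervals. The coefficient in $m_{x,k}$ is $(-1)^p$ times the volume of the set of $u_1<\dots<u_p$ for which $u_i$ lies in an interval marked $G_i$. This volume is a Riemann sum, equal to $2^{-p}(2k\varepsilon)^p/p!+O_p(\varepsilon)$. This proves (i).

For (ii), let $D(s)=e^{sH}e^{-sK}e^{-sV}$. Differentiation gives
$$D'(s)D(s)^{-1}=e^{sH}\big(V-e^{-sK}Ve^{sK}\big)e^{-sH}.$$
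The right-hand side is the difference of two conjugates of $V$. Applying Proposition 3 to each term of $V$ shows that both are within $CsN$ of $V$. By Grönwall's inequality, $\|D(\varepsilon/2)^{\pm1}\|\le e^{C\varepsilon^2N}$. Since $S=e^{-\varepsilon H/2}D(\varepsilon/2)$, it follows that
$$e^{-C\varepsilon^2N}e^{-\varepsilon H}\le T\le e^{C\varepsilon^2N}e^{-\varepsilon H}.$$
Operator monotonicity of the logarithm now gives $\|H_\varepsilon-H\|\le C\varepsilon N$. ∎
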